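\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{remark}{Remark}

\newcommand{\E}{\mathcal{E}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\av}[1]{\langle #1\rangle}

\title{Non-Gaussian $\Phi^4$ measures on fractals and other rough spaces\\
in every spectral dimension below four}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Non-Gaussian $\Phi^4$ measures are constructed on spaces whose heat kernel satisfies an upper bound and a near-diagonal lower bound with spectral dimension $d<4$. This is the whole subcritical range. No smoothness, symmetry or reflection positivity is assumed, and only the mass is renormalized. We show that the two-point function of the interacting model can be controlled, one scale at a time, by the Green function of a linear problem built from the model itself. The resulting bounds hold on every finite weighted graph that satisfies a Nash inequality. The continuum measures are obtained as subsequential limits, for small coupling or large mass. Examples include all generalized Sierpi\'nski carpets in $\mathbb{R}^4$.
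\end{abstract}

\section{Introduction}
\label{sec:1}

Our subject is the Euclidean field theory formally given by
\begin{equation}\label{formal}
d\mu\;\propto\;\exp\Bigl(-\frac12\,\E(\varphi)-\int_X\Bigl(\frac{\lambda}{4}\varphi^4+\frac{\nu}{2}\varphi^2\Bigr)dm\Bigr)\,D\varphi ,
\end{equation}
where $(X,m)$ is a finite measure space, $\E$ is a Dirichlet form on $L^2(m)$ and $\lambda>0$. The space may be a fractal. Its \emph{spectral dimension} $d$ is defined by the behaviour $p_s(x,x)\asymp s^{-d/2}$ of the heat kernel for small $s$, and it need not be an integer. By power counting, the model is super-renormalizable when $d<4$, and the term of order $\lambda^k$ in the mass $\nu$ diverges when $d\ge4-2/k$. Thus Wick ordering is insufficient for $d\ge3$, a third counterterm appears at $d=10/3$, and the number of counterterms tends to infinity as $d\uparrow4$. We study whether (\ref{formal}) can be given a non-Gaussian meaning on a general space for every $d<4$.

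We prove that it can. We discretize $X$ and choose a position-dependent mass $\nu$ for each discretization. Neither the coupling nor the field is rescaled. If $\lambda$ is small or the physical mass is large, the discrete measures are tight and every limit point is non-Gaussian. Its covariance is the free one up to $O(\lambda)$, and its fourth cumulant is the $\Phi^4$ vertex up to $O(\lambda^2)$ (Theorem~\ref{th:cont}). The threshold $d=4$ is the natural one, since the corresponding scaling limits on $\mathbb{Z}^d$, $d\ge4$, are Gaussian \cite{Aiz,ADC,Fro}.

The counterterms are never expanded in powers of $\lambda$. We start from a very large mass and repeatedly apply the rule
\begin{equation}\label{rule}
\nu(x)\ \longmapsto\ \nu(x)-\frac1{2\chi(x)},\qquad
\chi(x)=\int\av{\varphi(x)\varphi(y)}\,dm(y).
\end{equation}
The key point is that the current two-point function can be regarded as the Green function of a linear operator. For that operator, (\ref{rule}) exactly doubles $\chi$ at every site. Correlation inequalities place the new two-point function pointwise between two Green functions of this linear problem. Such pointwise bounds cannot be iterated directly, because their errors add up to the divergent mass shift. However, they imply comparisons of the associated Dirichlet forms, and these can be iterated with summable errors. No regularity of the heat kernel enters the argument.

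The models on $\mathbb{R}^2$ and $\mathbb{R}^3$ are classical, see \cite{GJ,BFS2}. The $\Phi^4_3$ measure on smooth closed manifolds was constructed in \cite{BDFT}. The full subcritical range has been reached in flat space, by changing the noise \cite{CMW} or by using a fractional Laplacian \cite{DGR}. These works use the differentiable structure of the underlying space. Fractals were proposed as a realization of non-integer dimension in \cite{GMA}, and field theories on them were studied in \cite{Eyink}. The closest work we know of is that of Chen and Yang \cite{CY}, who treat stochastic quantization on rough metric measure spaces in the regime where Wick ordering is the only renormalization. To our knowledge, no construction on fractals was available for $3\le d<4$.

Several of our tools are taken from earlier work. The correlation inequalities, and their use to prove that a limit is non-Gaussian, are due to Brydges, Fr\"ohlich and Sokal \cite{BFS1,BFS2}. Their construction in dimensions two and three uses explicit counterterms; see \cite{BF} for the inequalities of higher order. Differential inequalities in the mass, controlled by the bubble diagram, go back to \cite{Aiz,Sokal}. There the bubble is estimated by the infrared bound, which rests on reflection positivity and is not available here. An additional mass serves as the scale parameter in \cite{BD}. Inductions on scales that use only correlation inequalities appear, for translation invariant models in high dimensions, in \cite{DCP}. What we add is the local rule (\ref{rule}) and the induction on Dirichlet forms, which replaces the infrared bound.

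As in \cite{BFS2}, the continuum limit is taken along subsequences. We do not prove that it is unique, and we do not treat the low temperature phase or the dynamics.

Section~\ref{sec:2} fixes the notation and recalls the correlation inequalities. Section~\ref{sec:3} contains the estimates on finite graphs. The continuum limit is taken in Section~\ref{sec:4}, and examples are given in Section~\ref{sec:5}.

\section{Preliminaries and notation}
\label{sec:2}

Let $V$ be a finite set with weights $m(x)>0$ and symmetric conductances $c(x,y)\ge0$. Integrals, the inner product $(\cdot,\cdot)$ and the norms $\|\cdot\|_p$ refer to the measure $m$, and we write $dx$ for $dm(x)$. We put $m_{\min}=\min m$ and define the Laplacian $L$ by
$$
\E(f)=(f,Lf)=\frac12\sum_{x,y}c(x,y)\bigl(f(x)-f(y)\bigr)^2 .
$$
A kernel $K$ acts by $Kf(x)=\int K(x,y)f(y)\,dy$. In products of operators, a function stands for multiplication by that function. We write $K\preceq K'$ if $K(x,y)\le K'(x,y)$ for all $x,y$. The operator norm on $L^2$ is $\|K\|$, and
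$$
\|K\|_*=\|K\|_{L^2\to L^\infty}=\max_x\|K(x,\cdot)\|_2 .
$$
To a symmetric kernel $K\succeq0$ we associate the Dirichlet form
\begin{equation}\label{defD}
\D_K(f)=\frac12\iint K(x,y)\bigl(f(x)-f(y)\bigr)^2dx\,dy=\int (K1)f^2-(f,Kf).
\end{equation}
Observe that $K\preceq K'$ implies $\D_K\le\D_{K'}$.

For $t>0$ let $G_t=(L+t)^{-1}$. Then $G_t\succeq0$ and $G_t1=1/t$. Our only assumption on the graph will be that, for some $\kappa,M>0$ and $\gamma\in(0,1)$,
\begin{equation}\label{bubble}
\|G_t\|_*\le\kappa\,t^{-\gamma},\qquad t\ge M .
\end{equation}
This follows from a Nash inequality. Suppose that $0<d<4$ and
\begin{equation}\label{nash}
\|f\|_2^2\le s\,\E(f)+A\,s^{-d/2}\|f\|_1^2,\qquad 0<s\le1 .
\end{equation}
Optimizing in $s$ gives $\|f\|_2^{2+4/d}\le C(\E(f)+\|f\|_2^2)\|f\|_1^{4/d}$. By \cite[Theorem~2.1]{CKS} we then have $\|e^{-sL}\|_*\le C\min(s,1)^{-d/4}$. Integrating against $e^{-ts}$, we obtain (\ref{bubble}) for every $M\ge1$, with $\gamma=1-d/4$ and $\kappa=\kappa(A,d)$.

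Fix $\lambda>0$. For any function $\nu:V\to\mathbb{R}$, formula (\ref{formal}) with Lebesgue measure on $\mathbb{R}^V$ defines a probability measure. We denote its normalizing constant by $Z^\nu$ and its expectation by $\av{\cdot}^\nu$. The two-point function $S^\nu(x,y)=\av{\varphi(x)\varphi(y)}^\nu$ is a positive definite kernel. The fourth cumulant is $u_4(x_1,\dots,x_4)$. We write $\varphi(f)=(\varphi,f)$, and $u_4(f_1,\dots,f_4)$ for the cumulant of the $\varphi(f_i)$. For any function $\delta$, differentiation gives
\begin{equation}\label{deriv}
\frac{d}{ds}S^{\nu-s\delta}(x,y)=\int\delta(z)\Bigl(S(x,z)S(z,y)+\frac12u_4(x,y,z,z)\Bigr)dz ,
\end{equation}
where the right-hand side is evaluated at the mass $\nu-s\delta$.

We shall use two classical facts, valid for all ferromagnetic pair interactions and site-dependent single-spin weights. The first is Griffiths' inequalities \cite{GJ}: the moments $\av{\varphi(x_1)\cdots\varphi(x_k)}^\nu$ are nonnegative and nonincreasing in $\nu$.

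The second is the random walk representation \cite{BFSp,FFS}. Let $(Y_r)$ be the Markov chain generated by $-L$, with local times $\ell_r(z)=m(z)^{-1}\int_0^r1_{\{Y_u=z\}}du$. Define measures $\rho^\nu_{xy}$ on nonnegative functions $\ell$ by
\begin{gather*}
\int H\,d\rho^\nu_{xy}=\frac1{m(y)}\int_0^\infty\mathbb{E}_x\bigl[1_{\{Y_r=y\}}\,\omega^\nu(\ell_r)H(\ell_r)\bigr]dr,\\
\omega^\nu(\ell)=e^{-\int(\nu\ell+\lambda\ell^2)}\,Z^{\nu+2\lambda\ell}/Z^\nu .
\end{gather*}
Then, for every polynomial $F$,
\begin{equation}\label{rw}
\av{\varphi(x)F}^\nu=\sum_y\int\Bigl\langle\frac{\partial F}{\partial\varphi(y)}\Bigr\rangle^{\nu+2\lambda\ell}d\rho^\nu_{xy}(\ell).
\end{equation}
In particular, $\rho^\nu_{xy}$ has total mass $S^\nu(x,y)$.

The next lemma is due to Brydges, Fr\"ohlich and Sokal \cite{BFS1}. We recall their proof to make clear that $m$ and $\nu$ may depend on the site. With $S=S^\nu$, put
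\begin{align*}
T&=\int S(x_1,z)S(x_2,z)S(x_3,z)S(x_4,z)\,dz,\\
W_{ij|kl}&=\iint S(x_i,z)S(x_j,z)\,S(z,w)^2\,S(x_k,w)S(x_l,w)\,dz\,dw .
\end{align*}

\begin{lemma}\label{le:skel}
Each moment $\av{\varphi(x_1)\cdots\varphi(x_{2k})}^\nu$ is at most the corresponding moment of the centred Gaussian field with covariance $S$. In particular $u_4\le0$. Moreover,
\begin{equation}\label{skel}
0\le u_4(x_1,\dots,x_4)+6\lambda T\le18\lambda^2\bigl(W_{12|34}+W_{13|24}+W_{14|23}\bigr).
\end{equation}
\end{lemma}

\begin{proof}
The first assertion follows by induction from (\ref{rw}) and Griffiths' inequalities. Let $\Delta_\ell=S-S^{\nu+2\lambda\ell}$ and $\rho=\rho^\nu$. By (\ref{rw}),
\begin{equation}\label{u4rw}
-u_4=\int\Delta_\ell(x_3,x_4)\,d\rho_{x_1x_2}+\int\Delta_\ell(x_2,x_4)\,d\rho_{x_1x_3}+\int\Delta_\ell(x_2,x_3)\,d\rho_{x_1x_4}.
\end{equation}
From (\ref{deriv}) and $u_4\le0$ we get
\begin{equation}\label{Dup}
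0\preceq\Delta_\ell\preceq2\lambda\,S\ell S .
\end{equation}
Since $\omega^\nu(\ell+\ell')=\omega^\nu(\ell)\,\omega^{\nu+2\lambda\ell}(\ell')$, the Markov property gives
\begin{align}
\int\ell(z)\,d\rho_{xy}&=\int(S-\Delta_\ell)(z,y)\,d\rho_{xz}\le S(x,z)S(z,y),\label{split1}\\
\int\ell(z)\ell(w)\,d\rho_{xy}&\le S(x,z)S(z,w)S(w,y)+S(x,w)S(w,z)S(z,y).\label{split2}
\end{align}
The first inequality in (\ref{skel}) follows from (\ref{u4rw})--(\ref{split1}).

We now insert this inequality in (\ref{deriv}) along the path $\nu+2s\lambda\ell$, $0\le s\le1$. Using also $\Delta_{s\ell}\preceq2s\lambda S\ell S$, we find
\begin{align*}
\Delta_\ell(x,y)\ge{}&2\lambda(S\ell S)(x,y)-4\lambda^2(S\ell S\ell S)(x,y)\\
&-6\lambda^2\iint\ell(z)S(z,w)^2S(x,w)S(y,w)\,dz\,dw .
\end{align*}
By (\ref{Dup}) and (\ref{split1}),
$$
\int\ell(z)\,d\rho_{xy}\ge S(x,z)S(z,y)-2\lambda\int S(x,w)S(y,w)S(w,z)^2dw .
$$
Together with (\ref{split1}) and (\ref{split2}), these bounds show that the first term on the right of (\ref{u4rw}) is at least
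$$
2\lambda T-\lambda^2\bigl(10W_{12|34}+4W_{13|24}+4W_{14|23}\bigr).
$$
Adding the analogous bounds for the other two terms completes the proof.
\end{proof}

\section{Renormalization of the mass. Finite graphs}
\label{sec:3}

Let $0<\theta\le1$. We say that a symmetric kernel $S\succeq0$ is \emph{$\theta$-close to $G_t$} if
\begin{equation}\label{close}
\frac\theta t\le S1\le\frac1t\qquad\text{and}\qquad\theta^2\,\D_{G_t}\le\D_S\le\D_{G_t}.
\end{equation}
In that case (\ref{defD}) gives
$$
(f,(S-G_t)f)=\int\Bigl(S1-\frac1t\Bigr)f^2+\D_{G_t}(f)-\D_S(f).
$$
The integral lies between $-(1-\theta)\|f\|_2^2/t$ and $0$. The difference of forms lies between $0$ and $(1-\theta^2)\|f\|_2^2/t$. Hence
\begin{equation}\label{opclose}
\|S-G_t\|\le\frac{1-\theta^2}{t}.
\end{equation}

The proof of Theorem~\ref{th:two} rests on three lemmas. The first concerns the linear problem. Let $S\succeq0$ be symmetric and positive definite, and let $\chi=S1$. The operator $S\chi^{-1}$ has a nonnegative kernel and fixes the positive function $\chi$, so its spectral radius is $1$. For $1/2\le a\le1$ we may therefore define
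\begin{equation}\label{Ra}
R_a=\Bigl(S^{-1}-\frac{1-a}{\chi}\Bigr)^{-1}=\sum_{k\ge0}(1-a)^k(S\chi^{-1})^kS,\qquad R=R_{1/2}.
\end{equation}
These kernels are symmetric and nonnegative, they decrease entrywise as $a$ increases, and $R_a1=\chi/a$. If $S=G_t$, then $R=G_{t/2}$.

\begin{lemma}\label{le:lin}
Let $S$ be as above and $\theta$-close to $G_t$.
\begin{enumerate}
\item[(i)] $R$ is $\theta$-close to $G_{t/2}$.
\item[(ii)] If $0\le\varepsilon\le1$ and $\widetilde S$ is a symmetric kernel with $R_{(1+\varepsilon)/2}\preceq\widetilde S\preceq R$, then $\widetilde S$ is $\theta/(1+\varepsilon)$-close to $G_{t/2}$.
\item[(iii)] The following bound holds:
$$
\|R\|_*\le\Bigl(1+\frac{1-\theta^2}{\theta}\Bigr)\|S\|_*+\frac1{2\theta}\|G_{t/2}\|_* .
$$
\end{enumerate}
\end{lemma}

\begin{proof}
The self-adjoint operator $N=\chi^{-1/2}S\chi^{-1/2}$ has spectrum in $(0,1]$, and
$$
R_a=\chi^{1/2}N\bigl(1-(1-a)N\bigr)^{-1}\chi^{1/2}.
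$$
By (\ref{defD}),
\begin{equation}\label{psi}
a^2\D_{R_a}(f)=\bigl(\chi^{1/2}f,\ \psi_a(N)\,\chi^{1/2}f\bigr),\qquad\psi_a(n)=\frac{a(1-n)}{1-n+an}.
\end{equation}
We have $\psi_1(n)=1-n$ and
$$
\psi_{1/2}(n)=\frac{1-n}{2-n}=\min_{y\in\mathbb{R}}\bigl\{(1-n)y^2+(1-y)^2\bigr\}.
$$
Diagonalizing $N$, we conclude that
\begin{equation}\label{infconv}
\D_R(f)=4\min_v\Bigl\{\D_S(v)+\int\chi\,(f-v)^2\Bigr\}.
\end{equation}
The same identity holds with $(G_{t/2},G_t,1/t)$ in place of $(R,S,\chi)$. By (\ref{close}), each of the two terms in braces lies between $\theta^2$ and $1$ times its counterpart for $G_t$. Thus $\theta^2\D_{G_{t/2}}\le\D_R\le\D_{G_{t/2}}$. Since $R1=2\chi$, this proves (i).

Let $a=(1+\varepsilon)/2$. Then $2\chi/(1+\varepsilon)\le\widetilde S1\le2\chi$ and $\D_{R_a}\le\D_{\widetilde S}\le\D_R$. As $\psi_a(n)$ is nondecreasing in $a$, (\ref{psi}) gives $\D_{R_a}\ge(1+\varepsilon)^{-2}\D_R$. Now (ii) follows from (i).

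For (iii), put $\delta=1/(2\chi)$, so that $\delta\le t/(2\theta)$. The resolvent identity gives
$$
R=S+S\delta R=S+S\delta\,(R-G_{t/2})+S\delta\,G_{t/2}.
$$
By (i) and (\ref{opclose}), $\|\delta(R-G_{t/2})\|\le(1-\theta^2)/\theta$. Also $\|S\delta\|_{L^\infty\to L^\infty}\le1/(2\theta)$, because $S1\le1/t$. Taking the norm $\|\cdot\|_*$ proves (iii).
\end{proof}

The second lemma compares the effect of the rule (\ref{rule}) on the interacting model with its effect on the linear problem.

\begin{lemma}\label{le:nonlin}
Let $S=S^\nu$ be $\theta$-close to $G_t$, and let $\chi$, $R_a$ and $R$ be as in (\ref{Ra}). Put $\delta=1/(2\chi)$. If $3\lambda\|R\|_*^2/\theta\le\varepsilon\le1$, then
$$
R_{(1+\varepsilon)/2}\preceq S^{\nu-\delta}\preceq R .
$$
\end{lemma}

\begin{proof}
We use the following comparison principle. Let $\eta\ge0$ be a function, and let $K_1(s)$ and $K_2(s)$ be nonnegative kernels of class $C^1$ in $s$ with
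$$
K_1(0)=K_2(0),\qquad K_1'\preceq K_1\eta K_1,\qquad K_2'\succeq K_2\eta K_2 .
$$
Then $K_1\preceq K_2$. Indeed, $H=K_1-K_2$ satisfies $H'\preceq K_1\eta H+H\eta K_2$. The coefficients of this linear system are nonnegative, so Gronwall's lemma applies to the largest positive part of an entry of $H$.

Let $S_s=S^{\nu-s\delta}$, $0\le s\le1$. By (\ref{deriv}) and $u_4\le0$, we have $S_s'\preceq S_s\delta S_s$. The corresponding equation, with initial value $S$, is solved by $R_{1-s/2}$. Hence $S_s\preceq R_{1-s/2}\preceq R$.

On the other hand, (\ref{deriv}) and the first inequality in (\ref{skel}) give
$$
S_s'\succeq S_s(\delta-3\lambda b_s)S_s,\qquad b_s(w)=\int\delta(z)S_s(w,z)^2dz .
$$
Since $t/2\le\delta\le t/(2\theta)$ and $0\preceq S_s\preceq R$,
$$
3\lambda\,b_s(w)\le3\lambda\,\frac t{2\theta}\,\|R\|_*^2\le\varepsilon\,\delta(w).
$$
Thus $S_s'\succeq S_s(1-\varepsilon)\delta S_s$. The corresponding equation is solved by $R_{1-s(1-\varepsilon)/2}$, and the comparison principle at $s=1$ gives the lower bound.
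\end{proof}

The third lemma starts the induction at a mass so large that the interaction is negligible on the given graph.

\begin{lemma}\label{le:start}
Let $\nu\equiv t>0$ and $\varepsilon\ge3\lambda/(t^2m_{\min})$. Then $S^\nu\preceq G_t$, and $S^\nu$ is $1/(1+\varepsilon)$-close to $G_t$.
\end{lemma}

\begin{proof}
Write $S=S^\nu$. Integration by parts gives $(L+t)S=I-\lambda Q$, where $Q(x,y)=\av{\varphi(x)^3\varphi(y)}^\nu$. By Griffiths' inequalities and Lemma~\ref{le:skel},
$$
0\le Q(x,y)\le3S(x,x)S(x,y).
$$
The lower bound gives $S\preceq G_t$, and so $S(x,x)\le1/(t\,m_{\min})$. Therefore $\lambda Q\preceq\varepsilon tS$, that is, $(L+(1+\varepsilon)t)S\succeq I$. It follows that $S\succeq G_{(1+\varepsilon)t}$. Finally, $\D_{G_t}$ is the quadratic form of $L/(t(L+t))$, so $\D_{G_{(1+\varepsilon)t}}\ge(1+\varepsilon)^{-2}\D_{G_t}$.
\end{proof}

We can now define the counterterm. Let $t_j=2^jM$. Given an integer $J$, set
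\begin{equation}\label{flow}
\nu_J\equiv t_J,\qquad S_j=S^{\nu_j},\qquad\nu_{j-1}=\nu_j-\frac1{2\,S_j1},\qquad j=J,\dots,1,
\end{equation}
and $S_0=S^{\nu_0}$. The renormalized model is the one with mass $\nu_0$.

\begin{theorem}\label{th:two}
For every $\gamma\in(0,1)$ there are positive constants $c_\gamma$, $B$ and $C$, depending only on $\gamma$, with the following property. Assume that (\ref{bubble}) holds and that
\begin{equation}\label{small}
g:=\lambda\kappa^2M^{-2\gamma}\le c_\gamma .
\end{equation}
Then, for every sufficiently large $J$ and for $0\le j\le J$,
\begin{gather}
\frac1{2t_j}\le S_j1\le\frac1{t_j},\qquad\|S_j-G_{t_j}\|\le\frac{C\,g\,4^{-\gamma j}}{t_j},\label{two1}\\
\|S_j\|_*\le B\kappa\,t_j^{-\gamma}.\label{two2}
\end{gather}
Moreover, for $1\le j\le J$ and all $x,y\in V$,
\begin{equation}\label{two3}
0\le S_{j-1}(x,y)-S_j(x,y)\le C\kappa^2t_j^{1-2\gamma}.
\end{equation}
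\end{theorem}

\begin{proof}
Let $B=(1-2^{-\gamma/2})^{-1}$, and choose $\theta_*\in[1/2,1)$ such that
$$
1+\frac{1-\theta_*^2}{\theta_*}\le2^{\gamma/2}.
$$
Put
$$
\varepsilon_j=6\lambda B^2\kappa^2t_j^{-2\gamma}=6B^2g\,4^{-\gamma j},\qquad\theta_j=\prod_{i=j}^J\frac1{1+\varepsilon_i}.
$$
We fix $c_\gamma\le1/(18B^2)$ so small that (\ref{small}) implies $\sum_{i\ge0}\varepsilon_i\le1-\theta_*$. Then $\varepsilon_j\le1$, $\theta_j\ge\theta_*$ and $1-\theta_j^2\le Cg4^{-\gamma j}$.

We prove by downward induction that $S_j$ is $\theta_j$-close to $G_{t_j}$ and satisfies (\ref{two2}). Since $\gamma<1$, we have $\varepsilon_J\ge3\lambda/(t_J^2m_{\min})$ for all large $J$. The claim for $j=J$ then follows from Lemma~\ref{le:start} and (\ref{bubble}).

Assume the claim for some $j\ge1$, and let $R$ be the kernel (\ref{Ra}) associated with $S_j$. By Lemma~\ref{le:lin}(iii) and (\ref{bubble}),
\begin{equation}\label{Rbound}
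\|R\|_*\le2^{\gamma/2}B\kappa\,t_j^{-\gamma}+\kappa\,t_{j-1}^{-\gamma}=(2^{-\gamma/2}B+1)\kappa\,t_{j-1}^{-\gamma}=B\kappa\,t_{j-1}^{-\gamma}.
\end{equation}
As $\theta_j\ge1/2$, this gives $3\lambda\|R\|_*^2/\theta_j\le\varepsilon_{j-1}$. By Lemma~\ref{le:nonlin},
$$
R_{(1+\varepsilon_{j-1})/2}\preceq S_{j-1}\preceq R .
$$
Lemma~\ref{le:lin}(ii) shows that $S_{j-1}$ is $\theta_{j-1}$-close to $G_{t_{j-1}}$. The upper bound $S_{j-1}\preceq R$ and (\ref{Rbound}) give (\ref{two2}) for $j-1$. This completes the induction, and (\ref{two1}) follows from (\ref{close}) and (\ref{opclose}).

Finally, with $\delta=1/(2S_j1)\le t_j$, we have $0\preceq S_{j-1}-S_j\preceq R-S_j=S_j\delta R$. By the Cauchy--Schwarz inequality, the entries of the last kernel are at most $t_j\|S_j\|_*\|R\|_*$. This proves (\ref{two3}).
\end{proof}

The next theorem shows that the interaction survives the renormalization.

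\begin{theorem}\label{th:four}
Under the assumptions of Theorem~\ref{th:two}, the model with mass $\nu_0$ satisfies, for all functions $f$ and $f_1,\dots,f_4$ and all $k\ge1$,
\begin{gather}
\av{\varphi(f)^{2k}}\le(2k-1)!!\,M^{-k}\|f\|_2^{2k},\label{mom}\\
\Bigl|u_4(f_1,\dots,f_4)+6\lambda\int\prod_{i=1}^4G_Mf_i\Bigr|\le\frac{Cg^2}{M^2}\prod_{i=1}^4\|f_i\|_2,\label{vertex}\\
u_4(1,1,1,1)\le-\frac{3\lambda\,m(V)}{16M^4},\label{nontriv}
\end{gather}
where $C$ depends only on $\gamma$.
\end{theorem}

\begin{proof}
Write $S=S_0$ and $\beta=B\kappa M^{-\gamma}$, so that $\lambda\beta^2=B^2g$. Both $S$ and $G_M$ have norm at most $1/M$ on $L^2$, since they are symmetric and nonnegative with row sums at most $1/M$. Both have $\|\cdot\|_*\le\beta$. Bound (\ref{mom}) follows from Lemma~\ref{le:skel}, applied after replacing $f$ by $|f|$.

The kernel $S(z,w)^2$ is symmetric with row sums at most $\beta^2$, so its norm on $L^2$ is at most $\beta^2$. Let $v_i=S|f_i|$. The integral of $W_{12|34}$ against $\prod_i|f_i(x_i)|$ is therefore at most
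\begin{equation}\label{Wb}
\beta^2\|v_1v_2\|_2\|v_3v_4\|_2\le\beta^4M^{-2}\prod_i\|f_i\|_2 ,
\end{equation}
and the other two terms $W$ satisfy the same bound. By (\ref{skel}), this proves (\ref{vertex}) with $S$ in place of $G_M$. We now replace $S$ by $G_M$ in one factor at a time. We estimate the difference by (\ref{two1}), one further factor in $L^2$, and the remaining two in $L^\infty$. Each replacement costs at most $6\lambda\,(Cg/M)M^{-1}\beta^2\prod_i\|f_i\|_2$, which gives (\ref{vertex}).

For $f_i=1$, the left-hand side of (\ref{Wb}) equals $\beta^2\|S1\|_4^4$. Hence (\ref{skel}) gives
$$
u_4(1,1,1,1)\le(-6\lambda+54\lambda^2\beta^2)\|S1\|_4^4\le-3\lambda\|S1\|_4^4 ,
$$
because $18B^2g\le1$. Since $S1\ge1/(2M)$, we obtain (\ref{nontriv}).
\end{proof}

\begin{remark}
The graph enters these bounds only through (\ref{bubble}). The constants do not depend on the volume, the degrees or the range of the conductances. Only the choice of $J$ depends on $m_{\min}$. The function $\nu_0$ is invariant under all automorphisms of the weighted graph, so it is constant on a transitive graph.
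\end{remark}

\begin{remark}
Let $\gamma=1-d/4$. Step $j$ of (\ref{flow}) lowers the mass by $t_j/2+O(\lambda t_j^{d/2-1})$. For $d\ge2$ these corrections are not summable in $j$, which reflects the ultraviolet divergence. The proof needs only the summability of the relative errors $\varepsilon_j=O(\lambda t_j^{d/2-2})$, and this is exactly the condition $d<4$.
\end{remark}

\section{Renormalization of the mass. Continuum limit}
\label{sec:4}

Let $(X,m)$ be a finite measure space. Let $P_s=e^{-sL}$ be a strongly continuous symmetric Markov semigroup on $L^2(m)$, with $P_s1=1$, Dirichlet form $\E$ and kernel $p_s$. From now on $G_t=(L+t)^{-1}$ is the resolvent on $X$. We assume that there are constants $0<d<4$ and $c>0$ such that, for every $0<s\le1$:
\begin{enumerate}
\item[(H1)] $p_s\le c^{-1}s^{-d/2}$;
\item[(H2)] there is a finite measurable partition of $X$ into cells $Q$ such that $m(Q)\ge c\,s^{d/2}$ and $p_s\ge c\,s^{-d/2}$ on each $Q\times Q$.
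\end{enumerate}
By (H1), $L$ has compact resolvent. For $\sigma\in\mathbb{R}$ we denote by $H^\sigma$ the Hilbert space with norm $\|(1+L)^{\sigma/2}f\|_2$.

We fix a number $d'$ with $\max(d,2)<d'<4$. For $d\ge2$ it may be as close to $d$ as we wish. Let $s_n=2^{-n}$ and $\tau_n=s_n^{d/d'}$, so that $s_n/\tau_n\to0$. Let $V_n$ be a partition as in (H2) at scale $s_n$. We make it a weighted graph with weights $m(Q)$ and conductances
$$
c_n(Q,Q')=\frac1{\tau_n}\int_Q\int_{Q'}p_{\tau_n}(x,y)\,dx\,dy .
$$
Functions on $V_n$ are identified with piecewise constant functions on $X$. The Dirichlet form of the graph is then the restriction to these functions of
$$
\E_n(f)=\tau_n^{-1}\bigl(f,(1-P_{\tau_n})f\bigr).
$$
Let $\Pi_n$ be the orthogonal projection onto the piecewise constant functions. Operators on $V_n$ are extended to $L^2(m)$ by composition with $\Pi_n$, and $G_t^n$ denotes the resolvent of the graph.

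\begin{lemma}\label{le:approx}
The graphs $V_n$ satisfy (\ref{nash}) with exponent $d'$ and $A=1/c$. Moreover, $G_t^nf\to G_tf$ in $L^2(m)$ for all $t>0$ and $f\in L^2(m)$.
\end{lemma}

\begin{proof}
Let $f$ be piecewise constant. If $\tau_n\le s\le1$, then $(1-P_s)/s\le(1-P_{\tau_n})/\tau_n$ by the spectral theorem. Hence, by (H1),
$$
\|f\|_2^2=(f,(1-P_s)f)+(f,P_sf)\le s\,\E_n(f)+c^{-1}s^{-d'/2}\|f\|_1^2 .
$$
If $s<\tau_n$, then $m(Q)\ge c\,\tau_n^{d'/2}\ge c\,s^{d'/2}$ for all cells, so $\|f\|_2^2\le c^{-1}s^{-d'/2}\|f\|_1^2$. This proves the first assertion.

By (H2), $m(Q)\,p_{s_n}\ge c^2$ on $Q\times Q$. For $v$ in the domain of $\E$ it follows that
\begin{align*}
\|v-\Pi_nv\|_2^2&=\sum_Q\frac1{2m(Q)}\iint_{Q\times Q}\bigl(v(x)-v(y)\bigr)^2dx\,dy\\
&\le c^{-2}\bigl(v,(1-P_{s_n})v\bigr)\le c^{-2}s_n\,\E(v).
\end{align*}
Since $\E_n\le\E$ and $\E_n\le\tau_n^{-1}\|\cdot\|_2^2$, we obtain
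$$
\E_n(\Pi_nv)^{1/2}\le\bigl(1+c^{-1}(s_n/\tau_n)^{1/2}\bigr)\E(v)^{1/2}.
$$
Now $(f,G^n_tf)$ is the maximum of $2(f,v)-\E_n(v)-t\|v\|_2^2$ over piecewise constant $v$. The choice $v=\Pi_nG_tf$ gives $\liminf(f,G_t^nf)\ge(f,G_tf)$. Maximizing over all of $L^2(m)$ instead gives the opposite inequality for the upper limit, because $(1-P_{\tau_n})/\tau_n$ increases to $L$. Thus $(f,G_t^nf)\to(f,G_tf)$, and $G_t^nf\to G_tf$ weakly by polarization.

The functions $t\mapsto(f,G_t^nf)$ are convex with a differentiable limit, so their derivatives converge. This means that $\|G_t^nf\|_2\to\|G_tf\|_2$, and the convergence is strong.
\end{proof}

By Lemma~\ref{le:approx}, all the graphs $V_n$ satisfy (\ref{bubble}) for every $M\ge1$, with $\gamma=1-d'/4$ and the same $\kappa$. Given $\lambda$ and $M$ satisfying (\ref{small}), let $\mu_n$ be the $\Phi^4$ measure on $V_n$ with coupling $\lambda$ and the mass $\nu_0$ defined by (\ref{flow}). We take $J=J_n\ge n$ large enough for Theorem~\ref{th:two} and for $t_J\,m_{\min}\ge1$ to hold.

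\begin{theorem}\label{th:cont}
Assume (H1) and (H2) with $d<4$. There are positive constants $c_0$ and $C$, depending only on $c$, $d$ and $d'$, such that the following holds whenever $\lambda>0$, $M\ge1$ and
$$
\bar g:=\lambda M^{d'/2-2}\le c_0 .
$$
The measures $\mu_n$ are tight on $H^{-\sigma}$ for every $\sigma>d'/2-1$. Let $\mu$ be the limit of any weakly convergent subsequence. Then $f\mapsto\varphi(f)$ extends to a bounded map from $L^2(m)$ to every $L^p(\mu)$, $p<\infty$, and all joint moments of the $\varphi(f)$ converge along the subsequence. Furthermore:
\begin{enumerate}
\item[(i)] $\mu$ is not Gaussian. More precisely, $u_4(1,1,1,1)\le-3\lambda\,m(X)/(16M^4)$.
\item[(ii)] The odd moments vanish, (\ref{mom}) holds, and for all $f_i\in L^2(m)$,
\begin{align*}
\bigl|\av{\varphi(f_1)\varphi(f_2)}_\mu-(f_1,G_Mf_2)\bigr|&\le\frac{C\bar g}{M}\,\|f_1\|_2\|f_2\|_2,\\
\Bigl|u_4(f_1,\dots,f_4)+6\lambda\int_X\prod_{i=1}^4G_Mf_i\Bigr|&\le\frac{C\bar g^2}{M^2}\prod_{i=1}^4\|f_i\|_2 .
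\end{align*}
\item[(iii)] There are positive constants $C_1$ and $C_2$ such that, for all small $s$,
$$
C_1\,s^{1-d/2}\le\av{\|P_{s/2}\varphi\|_2^2}_\mu\le C_2\,s^{1-d'/2}.
$$
\end{enumerate}
\end{theorem}

\begin{proof}
We have $g=\kappa^2\bar g$, so (\ref{small}) holds with $c_0=c_\gamma/\kappa^2$. Let $S_j^n$ be the kernels (\ref{flow}) on $V_n$, and put
$$
I_n(s)=\av{\|P_{s/2}\varphi\|_2^2}_{\mu_n}=\iint p_s(x,y)S_0^n(x,y)\,dx\,dy .
$$
In the bounds for $I_n$, constants may depend also on $M$ and $m(X)$, but not on $n$ or $s$.

Let $s\le1/M$, and let $j$ be the least index with $t_j\ge1/s$, so that $t_j<2/s$. Suppose first that $j\le J_n$. Since $1-2\gamma=d'/2-1>0$, summing (\ref{two3}) gives $S_0^n\le S_j^n+Cs^{1-d'/2}$ pointwise. By (H1) and (\ref{two1}), $\iint p_sS_j^n\le Cs^{-d/2}/t_j$. Therefore
\begin{equation}\label{Iup}
I_n(s)\le C\,s^{1-d'/2}.
\end{equation}
If $j>J_n$, we sum (\ref{two3}) up to $J=J_n$ and use the pointwise bound $S_J^n\le1/(t_Jm_{\min})\le1$. This gives (\ref{Iup}) again.

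As $I_n$ is nonincreasing, (\ref{Iup}) shows that
$$
\av{\|\varphi\|_{H^{-\sigma}}^2}_{\mu_n}=\frac1{\Gamma(\sigma)}\int_0^\infty s^{\sigma-1}e^{-s}I_n(s)\,ds
$$
is bounded uniformly in $n$ for every $\sigma>d'/2-1$. The embeddings between the spaces $H^{-\sigma}$ are compact, so tightness follows.

For $f\in H^\sigma$, the variable $\varphi(f)$ is continuous on $H^{-\sigma}$, and (\ref{mom}) makes all its powers uniformly integrable. Hence the joint moments of such variables converge along the subsequence. By (\ref{mom}) and density, the same is true for $f\in L^2(m)$. Now (i) follows from (\ref{nontriv}). Assertion (ii) follows from the symmetry $\varphi\mapsto-\varphi$, (\ref{two1}), (\ref{vertex}) and Lemma~\ref{le:approx}. Here we use that the functions $G_M^nf_i$ converge in $L^2$ and are bounded in $L^\infty$ by (\ref{bubble}).

It remains to prove (iii). The function $\|P_{s/2}\varphi\|_2^2$ is continuous on $H^{-\sigma}$. By Lemma~\ref{le:skel}, its second moment under $\mu_n$ is at most $3I_n(s)^2$. Thus $I_n(s)$ converges along the subsequence to $\av{\|P_{s/2}\varphi\|_2^2}_\mu$, and the upper bound follows from (\ref{Iup}).

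For the lower bound, fix $s$ and $j$ as above and let $n\ge j$. By (\ref{two3}) and (\ref{two1}),
$$
I_n(s)\ge\Tr(P_sS_j^n)\ge\Tr(P_sG_{t_j}^n)-C\,4^{-\gamma j}\,s\,\Tr P_s .
$$
By (H1), $\Tr P_s=\iint p_{s/2}^2\le Cs^{-d/2}$. Since $P_s$ is of trace class, Lemma~\ref{le:approx} gives $\Tr(P_sG_{t_j}^n)\to\Tr(P_sG_{t_j})$. Finally, by (H2),
$$
\Tr(P_sG_{t_j})\ge\int_0^se^{-t_jr}\Tr P_{s+r}\,dr\ge e^{-2}s\iint p_s^2\ge e^{-2}c^3\,m(X)\,s^{1-d/2}.
$$
As $4^{-\gamma j}\to0$ when $s\to0$, the lower bound follows.
\end{proof}

\begin{remark}
Every $\lambda>0$ is allowed if $M$ is large enough. For $d>2$, the free field with covariance $G_M$ satisfies $\av{\|P_{s/2}\varphi\|_2^2}\asymp s^{1-d/2}$. Thus (iii) says that the interacting field has the same roughness in mean square, up to the loss $d'-d$, which can be chosen arbitrarily small in advance.
\end{remark}

\begin{remark}
The graphs $V_n$ were chosen because they are available on every space satisfying (H1) and (H2). The proof of Theorem~\ref{th:cont} uses only the two conclusions of Lemma~\ref{le:approx}. It therefore applies to any other conductances on partitions of $X$ for which those conclusions hold, including nearest-neighbour ones.
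\end{remark}

\section{Examples}
\label{sec:5}

Let $(X,\varrho)$ be a compact metric space in which balls of radius $r\le1$ have measure comparable to $r^{d_f}$. Suppose that the semigroup is conservative and that, for some $d_w>0$ and all $s\le1$,
\begin{equation}\label{hk}
p_s(x,y)\le Cs^{-d_f/d_w},\qquad p_s(x,y)\ge C^{-1}s^{-d_f/d_w}\quad\text{if }\varrho(x,y)\le s^{1/d_w}.
\end{equation}
Choose a maximal $\frac12s^{1/d_w}$-separated set, and assign each point of $X$ to a nearest element of this set. Each resulting cell has diameter at most $s^{1/d_w}$ and contains a ball of radius $\frac15s^{1/d_w}$. Hence (H1) and (H2) hold with $d=2d_f/d_w$. The two hypotheses are also preserved by products of spaces and semigroups, and the spectral dimensions add. Theorem~\ref{th:cont} therefore applies in the following cases.

\emph{Sierpi\'nski carpets.} Brownian motion on a generalized Sierpi\'nski carpet satisfies (\ref{hk}) with $d_w\ge2$ \cite{BB}. For a carpet in $\mathbb{R}^n$ we have $d\le d_f<n$. So every generalized carpet in $\mathbb{R}^n$, $n\le4$, carries a non-Gaussian $\Phi^4$ measure.

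\emph{Products with the gasket.} The Sierpi\'nski gasket $\mathcal G$ satisfies (\ref{hk}) with $d=2\log3/\log5$ \cite{Barlow}. The spaces $\mathcal G\times\mathbb{T}^2$ and $\mathcal G\times\mathcal G\times\mathbb{T}$ have spectral dimensions close to $3.37$ and $3.73$. By power counting, the mass diverges in perturbation theory through order three on the first and through order seven on the second.

\emph{Measurable coefficients.} Let $L=-\operatorname{div}(a\nabla)$ on $\mathbb{T}^3$, where $a$ is symmetric, bounded, measurable and uniformly elliptic. Aronson's estimates \cite{Aronson} give (\ref{hk}) with $d=3$. A position-dependent mass therefore suffices to obtain a non-Gaussian limit, with no continuity assumption on $a$.

\emph{Fractional Laplacians.} For $L=(-\Delta)^\alpha$ on $\mathbb{T}^3$, with $0<\alpha\le1$, we have $d=3/\alpha$. The condition $d<4$ becomes $\alpha>3/4$, which is the full subcritical range treated in \cite{DGR} by stochastic quantization.

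\end{document}
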